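\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tX}{\widetilde X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\Osc}{\mathrm{Osc}}

\title{Horizon-Free Online Carpooling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the carpool problem, in which groups drawn from $n$ agents arrive over time and one member of each group must immediately be chosen to drive. The goal is to keep every agent close to her fair share, however long the system has been running. Ajtai, Aspnes, Naor, Rabani, Schulman, and Waarts (SODA 1995) proved that every randomized algorithm has expected unfairness $\Omega((\log n)^{1/3})$ against an oblivious adversary. The best upper bound in terms of $n$ is $O(\sqrt{\log n})$ (Kulkarni, Reis, and Rothvoss, 2024). A recent bound of $O((\log T)^{1/3})$ for $T$ rounds (Lei, 2026) is better only for limited horizons.

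We close this gap. There is a randomized online algorithm whose expected unfairness is $O((\log n)^{1/3})$ at every time, on every input of any length. The result holds for edge orientation with weights in $[0,1]$ and for carpools of arbitrary size.

It follows from a guarantee for individual agents. Given any $k\ge C\sqrt{\log\log n}$, an algorithm can ensure that a fixed agent, at a fixed time, deviates from her share by more than $O(k)$ with probability at most $e^{-k^3}$. The exponent $3$ is optimal. Our proof establishes existence and does not give an efficient algorithm.
\end{abstract}

\section{Introduction}

We study the carpool problem of Fagin and Williams~\cite{FW83}, a basic model for sharing a recurring chore. There are $n$ agents. Each day some of them travel together, and one has to drive. An agent's fair share grows by $1/r$ whenever she travels in a group of size $r$, and her \emph{imbalance} is the number of times she has driven minus her fair share. Ajtai et al.~\cite{AAN98} showed that groups of size two capture the whole problem up to a constant factor. This case is \emph{online edge orientation}: edges arrive one by one and must be oriented so that indegrees stay close to outdegrees.

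A carpool has no last day, so the classical guarantees depend only on the number of agents. For deterministic algorithms the optimal bound is $\Theta(n)$~\cite{AAN98}. The \emph{unfairness} of a randomized algorithm is the expected largest imbalance at the end of the worst fixed input, of any length. Ajtai et al.\ placed the optimal unfairness between $\Omega((\log n)^{1/3})$ and $O(\sqrt{n\log n})$; see also the discussion of this gap in~\cite{GKKS20}. Kulkarni, Reis, and Rothvoss~\cite{KRR24} reduced the upper bound to $O(\sqrt{\log n})$ by keeping the imbalance vector subgaussian.

Recent work has gone below the square root for inputs of limited length $T$. Bansal, Prabhu, Singla, and Sundaram~\cite{BPSS26} obtained $O((\log n)^{1/3})$ for $O(n)$ random edges of a regular graph. Lei~\cite{Lei26} then proved that all imbalances can be kept within $O((\log T)^{1/3})$ with high probability on any fixed input, as conjectured in~\cite{KRR24}. This matches the lower bound when $T$ is polynomial in $n$, but it gives no improvement over $O(\sqrt{\log n})$ once $T\ge\exp((\log n)^{3/2})$. To our knowledge, the original question has therefore remained open.

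\begin{center}
\emph{What is the optimal unfairness for $n$ agents when the horizon is unbounded?}
\end{center}

\subsection{Our Contribution}

We show that the answer is $\Theta((\log n)^{1/3})$. Theorem~\ref{thm:main} gives the upper bound, also for weighted edges, and Theorem~\ref{thm:groups} extends it to groups of any size. Both follow from Theorem~\ref{thm:tail}, which bounds the imbalance of one vertex at one time by $O(k)$ except with probability $e^{-k^3}$. Its only requirement on $k$ is $k=\Omega(\sqrt{\log\log n})$. A union bound over $T$ steps recovers the $O((\log T)^{1/3})$ bound of~\cite{Lei26} for a given $T$.

An unbounded horizon creates two difficulties.
\begin{itemize}
\item Events of tiny probability eventually happen. It is not enough to make failures unlikely; the algorithm has to recover from them.
\item Recovery has to be local. Between two edges at one vertex, the adversary can spend any amount of time elsewhere. An algorithm that restarts periodically, or after each failure, can be made to restart between every two edges at that vertex.
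\end{itemize}

Our algorithm knows $n$ and nothing else about the input. Its rule for choosing orientations comes from the minimax theorem and compactness, and we make no claim about running time.

\subsection{Our Techniques}

One part of our construction resembles the invariant of the \emph{stacking game} that Song, Tao, Wang, and Zhang~\cite{STWZ25} introduced for online MMS allocation of chores. They show that under greedy zero-sum updates, the sums of the largest coordinates stay below a fixed parabola forever. For updates to pairs among $m$ coordinates, their invariant says that any $r$ coordinates sum to at most $r(m-r)$. The zero-sum vectors with this property are exactly the vectors
\begin{equation}\label{eq:stack}
\sum_{i<j}\zeta_{ij}(\one_i-\one_j),\qquad \zeta_{ij}\in[-1,1].
\end{equation}
This region has a segment in every direction that the adversary can request, and its width depends only on the number of participating coordinates. Using it on all vertices gives the classical $O(n)$ bound. Our construction has similar segments on a sparse random set.

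\paragraph{Segments on a Sparse Random Set.}
We control the algorithm's state by comparing it with a random vector that is spread out along every line in the requested direction. A Gaussian has this property, but its tails are too heavy. Truncating it at $O(k)$ destroys the property only where both endpoints of the edge are large. We therefore declare each coordinate \emph{hot} with probability $e^{-\Theta(k^2)}$, arrange that large coordinates are almost always hot, and add segments as in~\eqref{eq:stack} between hot neighbors. If degrees are at most $2^{k^2}$, a coordinate has $k$ hot neighbors with probability $e^{-\Omega(k^3)}$. This is the source of the cube root. A further noise term makes the comparison exact, so no error accumulates over time.

\paragraph{Blocks, Reservoirs, and Debts.}
To bound degrees, we cut the history of each vertex into \emph{blocks}, each meeting at most $2^{k^2}$ other blocks. The imbalance of a finished block is released slowly into a \emph{reservoir}, and reservoirs are averaged along later edges. The averaging may occasionally demand a larger transfer than one edge can carry. We record the excess as a \emph{debt} between its two endpoints and repay it when they meet again. This gives the local recovery that we need.

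\subsection{Other Related Work}

For general vectors, Alweiss, Liu, and Sawhney~\cite{ALS21} obtained logarithmic online discrepancy through a linear restoring drift, and Aden-Ali~\cite{AA26} gave an efficient algorithm attaining the bound of~\cite{KRR24}. Fiat et al.~\cite{FKKMZ16} study carpooling on a given graph. Bansal et al.~\cite{BPSS26} also use a parabolic bound on top sums, to prove that greedy has imbalance $O(T^{1/3})$.

Several of our tools are borrowed. The transform in Section~\ref{sec:transform} is a functional form of Banaszczyk's~\cite{Ban98}, and we apply it along the tree of inputs as in~\cite{KRR24}. Non-Gaussian reference densities appear in recent work on vector balancing~\cite{AT26,GFL26}. Running an averaging process backward and charging a quadratic potential is standard in load balancing~\cite{RSW98,SS12}. Keeping a separate account for each pair goes back to the local greedy algorithm of~\cite{AAN98}.

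\section{Preliminaries}

\subsection{Model}

The vertex set is $[n]$. At step $t$, an edge $\{i_t,j_t\}$ with $i_t<j_t$ and a weight $\omega_t\in[0,1]$ arrive, and the algorithm irrevocably chooses $\sigma_t\in\{-1,1\}$. The imbalance vector is
\[
x(t)=\sum_{t'\le t}\sigma_{t'}\omega_{t'}(\one_{i_{t'}}-\one_{j_{t'}}).
\]
The adversary is \emph{oblivious}: the input does not depend on the algorithm's random choices.

\begin{definition}[Unfairness]
The unfairness of an algorithm is the supremum of $\E\|x(t)\|_\infty$ over all inputs and all $t$.
\end{definition}

We write $z_+=\max\{z,0\}$ and $z\wedge h=\min\{z,h\}$, and $\|\cdot\|$ is the Euclidean norm. All implied constants are absolute. An input is \emph{normalized} if each $\omega_t$ lies in $[3/4,1]$ and is a multiple of $2^{-t-1}$. There are finitely many normalized inputs of each length.

\begin{lemma}\label{lem:weights}
Suppose an algorithm guarantees $\E(|x_v(t)|-K)_+\le\delta$ for all $v,t$ on normalized inputs. Then some algorithm guarantees $\E(|x_v(t)|-4K-2)_+\le4\delta$ on all inputs.
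\end{lemma}
\begin{proof}
For $\ell\ge0$, send the edges with weight in $((3/4)^{\ell+1},(3/4)^\ell]$ to a separate copy. Divide their weights by $(3/4)^\ell$, and round the $t$-th one down to a multiple of $2^{-t-1}$. If $x^\ell$ is the imbalance of this copy, then $|x_v|\le\sum_\ell(3/4)^\ell(|x_v^\ell|+1/2)$. The claim follows from $\sum_\ell(3/4)^\ell=4$.
\end{proof}

\subsection{A Transform of Convex Functions}\label{sec:transform}

For a vector $u\ne0$ and a convex Lipschitz function $F$, define
\[
\T_uF(X)=\min_{|r|\le2}\ \max\bigl\{F(X+(r-\tfrac32)u),\ F(X+(r+\tfrac32)u)\bigr\}.
\]

\begin{definition}[Wide]
A density is \emph{wide along $u$} if, on each line parallel to $u$, every segment $\{X+ru:0\le r\le4\}$ carries at most $1/7$ of the integral over the line. A random vector is wide along $u$ if its law is a mixture of such densities, each on an affine subspace containing the direction $u$.
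\end{definition}

\begin{lemma}\label{lem:transform}
The function $\T_uF$ is convex and Lipschitz, and the following hold.
\begin{enumerate}
\item[(a)] For every $X$ there is $\sigma\in\{-1,1\}$ with $F(X+\sigma\tau u)\le\T_uF(X)$ for all $\tau\in[1/2,3/2]$.
\item[(b)] If $\tX$ is integrable and wide along $u$, then $\E\,\T_uF(\tX)\le\E F(\tX)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The maximum is jointly convex in $(X,r)$ and uniformly Lipschitz in $X$, which gives the first claim. For the minimizing $r$, the interval $[r-3/2,r+3/2]$ contains $[1/2,3/2]$ or $[-3/2,-1/2]$. Convexity then gives (a).

For (b), restrict to one line and identify it with $\mathbb R$, so that $u=1$. If $F$ is monotone there, one of the choices $r=\pm2$ gives $\T_uF\le F$. Otherwise $F$ tends to infinity in both directions, so $F(z)=F(z+3)$ for some $z$, and the minimum of $F$ is attained in $[z,z+3]$. Put $\kappa=F(z)-\min F$ and $I=[z-1/2,z+7/2]$.

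For $X\in I$, the choice $r=z+3/2-X$ gives $\T_uF(X)\le F(z)\le F(X)+\kappa$. To the right of $z+3$, the slope of $F$ is at least $\kappa/3$. For $X>z+7/2$, the choice $r=-2$ therefore gives $\T_uF(X)\le F(X-1/2)\le F(X)-\kappa/6$. The left side is symmetric. Since $I$ has at most $1/7$ of the mass, the average of $\T_uF-F$ on the line is at most $\frac17\kappa-\frac67\cdot\frac\kappa6=0$.
\end{proof}

\section{Our Algorithm}

In this section we prove the following two theorems.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is a randomized online algorithm for weighted edge orientation with unfairness $O((\log n)^{1/3})$.
\end{theorem}

\begin{theorem}\label{thm:tail}
There are constants $C,k_0$ with the following property. For all integers $k\ge k_0$ and $n\le\exp(2^{k^2/10})$, some randomized online algorithm satisfies
\[
\E\,(|x_v(t)|-Ck)_+\le e^{-k^3}
\]
for every input, every vertex $v$, and every time $t$. In particular, $\Pr[|x_v(t)|\ge Ck+1]\le e^{-k^3}$.
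\end{theorem}

Theorem~\ref{thm:main} follows by taking $k=\max\{k_0,\lceil(\ln n)^{1/3}\rceil\}$. For large $k_0$ we have $\ln n\le k^3\le2^{k^2/10}$, and hence $\E\|x(t)\|_\infty\le Ck+ne^{-k^3}\le Ck+1$. From now on $k$ is sufficiently large, the input is normalized, and
\[
\Delta=2^{k^2},\qquad \rho=\Delta^{-1/2},\qquad d=k^2+1 .
\]

\subsection{The Algorithm and an Overview of the Analysis}

\paragraph{The Algorithm.}
Each vertex has a sequence of \emph{blocks}, one of which is current. We write $a^-$ and $a^+$ for the blocks before and after $a$ at the same vertex. When an edge arrives, we join the current blocks of its endpoints by a \emph{link}, unless they are already linked. A block closes when it has $\Delta$ links. Thus the links form a simple graph of maximum degree at most $\Delta$ on the blocks. This graph depends only on the input, and one link may carry arbitrarily many edges.

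The $q$-th link at vertex $v$ occupies \emph{position} $(v,q)$, so a block consists of $\Delta$ consecutive positions. Each position has a \emph{flow} $f_{v,q}$. The two positions of a link have opposite flows, and unused positions have flow zero. Let $w_a$ be the total flow of block $a$. Halving a block repeatedly gives $d$ levels of \emph{dyadic intervals}, from the block itself down to single positions. Let $y_D$ be the total flow of a dyadic interval $D$. The \emph{state} is $X=(w,y)$; each block total is deliberately recorded in both $w$ and $y$.

We also keep a reservoir $Z_v$ for each vertex and a debt $Q_{ij}$ for each pair $i<j$. All quantities start at zero, and $w_{a^-}=0$ if $a$ is a first block. Algorithm~\ref{alg} lists the updates. Each step adds $\sigma\tau u$ to the state, where $\tau=\omega-\sigma\hat b\in[1/2,3/2]$. The \emph{direction} $u$ depends only on the input. Its $w$-part is $\one_a-\one_{a'}$, and its $y$-part has $2d$ nonzero entries, all $\pm1$.

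\begin{algorithm}[t]
\caption{Processing an edge $\{i,j\}$, $i<j$, of weight $\omega$}\label{alg}
Let $a,a'$ be the current blocks of $i,j$, and set $\hat b\gets0$\;
\If{$a$ and $a'$ are not linked}{
Link them, and define the \emph{transfer} of the new link as $b\gets\rho(Z_j-Z_i)$\;
$Z_i\gets Z_i+b+w_{a^-}/\Delta$ and $Z_j\gets Z_j-b+w_{(a')^-}/\Delta$\;
Let $\hat b$ be the point of $[-1/4,1/4]$ closest to $Q_{ij}+b$\;
$Q_{ij}\gets Q_{ij}+b-\hat b$\;
}
Output a sign $\sigma$, chosen as in Section~\ref{sec:reduction}\;
Add $\sigma\omega-\hat b$ to the flow of the link $\{a,a'\}$ at $i$, and subtract it at $j$\;
If $a$ or $a'$ now has $\Delta$ links, close it and make its successor current\;
\end{algorithm}

\begin{lemma}\label{lem:decomp}
At any time, let $a$ be the current block of $v$. Let $B_{v',m}$ be the sum of the last $m$ transfers between $v$ and $v'$, whenever that many exist. Then
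\[
|x_v|\le|w_a|+|w_{a^-}|+|Z_v|+\sum_{v'\ne v}\sum_{m\ge1}\bigl(|B_{v',m}|-m/4\bigr)_+ .
\]
\end{lemma}
\begin{proof}
Suppose $a$ has $p$ links. A fraction $p/\Delta$ of $w_{a^-}$, and the totals of all earlier blocks, have been released into $Z_v$. Also, $Q_{ij}$ is the sum of $b-\hat b$ over the links between $i$ and $j$. Hence
\[
x_v=w_a+(1-p/\Delta)w_{a^-}+Z_v-\sum_{j>v}Q_{vj}+\sum_{i<v}Q_{iv}.
\]
An update of a debt from $Q$ to $Q'$ satisfies $Q'_+\le(Q_++b-1/4)_+$. By induction, the debt between $v$ and $v'$ has positive part at most $\max_m(B_{v',m}-m/4)_+$. The negative part is symmetric.
\end{proof}

\paragraph{The Analysis.}
We first show that the signs can be chosen so that the state is no worse than a random \emph{comparison vector}, whose $w$-coordinates are $O(k)$ with high probability and whose $y$-coordinates are independent. This handles the first two terms of Lemma~\ref{lem:decomp}. We then write the reservoirs and the transfers as linear functions of $y$ with small coefficients, which handles the remaining terms.

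\subsection{Comparison Vectors and the Unfairness}\label{sec:reduction}

Fix a horizon $T$ for now, and keep the first $T+1$ blocks of each vertex, so that the state has finite dimension. None of the bounds will depend on $T$. The Laplace law of scale $\beta$ has density $e^{-|z|/\beta}/(2\beta)$.

\begin{proposition}\label{prop:compare}
There are $H=O(k)$, $\beta=O(k^2)$, and integrable random vectors $\tX_\pi=(W,Y)$, one for each input $\pi$ of length at most $T$, with the following properties.
\begin{enumerate}
\item[(a)] Each $\tX_\pi$ has mean zero. The coordinates of $Y$ are independent Laplace variables of scale $\beta$, and $\E(|W_a|-H)_+\le e^{-7k^3}$ for every block $a$.
\item[(b)] If $\pi'$ extends $\pi$ by one step with direction $u$, then $\E\,\T_uF(\tX_\pi)\le\E F(\tX_{\pi'})$ for every convex Lipschitz $F$.
\end{enumerate}
\end{proposition}

We say that a quantity computed by the algorithm is \emph{represented} by $c$ if $c$ depends only on the input, and the quantity equals $\ip cy$ at the end of the step in which it is computed and at all later times, whatever signs are chosen.

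\begin{proposition}\label{prop:reservoir}
(a) The value of a reservoir after any step is represented by a vector of norm $O(k\Delta^{-1/8})$. (b) The sum of any $m$ distinct transfers is represented by a vector of norm $O(k\sqrt m)$.
\end{proposition}

The next two subsections prove these propositions. We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Fix an input $\pi$ and a vertex $v$, and use the notation of Lemma~\ref{lem:decomp} at the end of $\pi$. Let $c$ represent $Z_v$ as in Proposition~\ref{prop:reservoir}(a). By the same statement, a single transfer has a representation of norm at most $\rho$. Together with part (b), this shows that $B_{v',m}$ has a representation $c_{v',m}$ with
\[
\|c_{v',m}\|\le\min\{m\Delta^{-1/2},\,O(k\sqrt m)\}\le O(\sqrt k)\,m\,(\Delta m)^{-1/4}.
\]
Define the convex Lipschitz function
\[
P_{\pi,v}(w,y)=(|w_a|-H)_++(|w_{a^-}|-H)_++(|\ip cy|-1)_++\sum_{v',m}\bigl(|\ip{c_{v',m}}y|-m/4\bigr)_+ .
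\]
By Lemma~\ref{lem:decomp}, its value at the state after $\pi$ is at least $(|x_v|-2H-1)_+$.

\emph{The penalty of the comparison vector.}
For any vector $c'$ and any $\mu\ge2\beta\|c'\|$ with $\mu>0$,
\[
\E e^{\ip{c'}Y/\mu}=\prod_D\bigl(1-\beta^2(c'_D)^2/\mu^2\bigr)^{-1}\le e^{1/2}.
\]
Hence $\E(|\ip{c'}Y|-r)_+\le4\mu e^{-r/\mu}$ for $r\ge0$. For large $k$ we may use $\mu=\Delta^{-1/10}$ for $c$, and $\mu=\frac m4(\Delta m)^{-1/5}$ for $c_{v',m}$. Thus
\begin{equation}\label{eq:penalty}
\E P_{\pi,v}(\tX_\pi)\le2e^{-7k^3}+4e^{-\Delta^{1/10}}+n\sum_{m\ge1}m\,e^{-(\Delta m)^{1/5}}\le e^{-2k^3}.
\end{equation}
The last step uses $(\Delta m)^{1/5}\ge(\Delta^{1/5}+m^{1/5})/2$ and $n\le\exp(\Delta^{1/10})$.

\emph{Choosing the signs.}
Let $\nu$ be any distribution over pairs $(\pi,v)$ with $|\pi|\le T$. Going from longer inputs to shorter ones, define
\[
F_\pi=\sum_v\nu(\pi,v)P_{\pi,v}+\sum_{\pi'}\T_{u(\pi')}F_{\pi'} .
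\]
Here $\pi'$ ranges over the one-step extensions of $\pi$ of length at most $T$, and $u(\pi')$ is the direction of the added step. All these functions are convex and Lipschitz.

By Lemma~\ref{lem:transform}(a), a deterministic online algorithm can choose its signs so that its states satisfy $F_{\pi'}(X_{\pi'})\le\T_{u(\pi')}F_{\pi'}(X_\pi)$ for every extension. Summing over the tree of inputs gives the first inequality below. The second is Jensen's inequality, and the third follows by summing Proposition~\ref{prop:compare}(b) over the tree:
\[
\sum_{\pi,v}\nu(\pi,v)P_{\pi,v}(X_\pi)\le F_\emptyset(0)\le\E F_\emptyset(\tX_\emptyset)\le\sum_{\pi,v}\nu(\pi,v)\,\E P_{\pi,v}(\tX_\pi).
\]
By~\eqref{eq:penalty}, this is at most $e^{-2k^3}$. There are finitely many deterministic algorithms and finitely many pairs $(\pi,v)$. The minimax theorem therefore gives a randomized algorithm with
\begin{equation}\label{eq:final}
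\E(|x_v(t)|-2H-1)_+\le e^{-2k^3}
\end{equation}
for every normalized input, every $v$, and every $t\le T$.

\emph{Removing the horizon.}
A deterministic algorithm assigns a sign to each of countably many finite normalized inputs. These assignments form a compact metrizable space, so the distributions over them are weakly compact. The distributions satisfying~\eqref{eq:final} up to time $T$ form a nonempty closed set, and these sets decrease with $T$. Some distribution lies in all of them. Lemma~\ref{lem:weights} completes the proof.
\end{proof}

\subsection{Analysis of the Comparison Vectors}

We now prove Proposition~\ref{prop:compare}. Set
\[
A=100,\quad \alpha=\tfrac1{200},\quad s=2A,\quad R=30sk,\quad \beta=8Ad,\quad \eta=e^{-10k^2}.
\]
Given the link graph of $\pi$, make the following independent random choices.
\begin{enumerate}
\item Each block $a$ is \emph{hot} with probability $\eta$, and \emph{cold} otherwise. Draw $U_a$ from $N(0,2s^2)$ if it is hot and from $N(0,s^2)$ if it is cold, in both cases conditioned on $[-R,R]$.
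\item Each link $e$ has a noise $\zeta_e$, which is zero with probability $\alpha$ and otherwise uniform on $[-A,A]$. It is \emph{active} if both ends of $e$ are hot.
\item Each block $a$ has a noise $L_a$, which is zero with probability $1-\eta$ and otherwise Laplace of scale $\beta$. It is \emph{active} if $a$ has at least $k$ hot neighbors.
\item Each coordinate of $Y$ is Laplace of scale $\beta$.
\end{enumerate}
The \emph{contribution} of a noise is its value if it is active, and zero otherwise. Let $\tX_\pi=(W,Y)$, where
\[
W=U+\sum_{e=\{a,a'\}:\ \zeta_e\text{ active}}\zeta_e(\one_a-\one_{a'})+\sum_{a:\ L_a\text{ active}}L_a\one_a .
\]
The first sum has the form~\eqref{eq:stack}, scaled by $A$ and restricted to linked hot blocks.

\begin{lemma}\label{lem:wide}
If $u$ is the direction of a step on a link of $\pi$, then $\tX_\pi$ is wide along $u$.
\end{lemma}
\begin{proof}
Let the link be $e=\{a,a'\}$. Condition on the types and $U$-values of all other blocks, and on the contributions of all noises except $\zeta_e,L_a,L_{a'}$. What remains of $W$ is $V=(V_1,V_2)$, namely $(U_a,U_{a'})$ plus the terms from these three noises. It is independent of $Y$.

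Call an outcome \emph{tame} if $L_a$ and $L_{a'}$ both contribute zero. For types $\chi,\chi'\in\{\mathrm c,\mathrm h\}$, let $\theta_{\chi\chi'}$ be the conditional probability that the outcome is tame and $a,a'$ have these types. Let $p_{\chi\chi'}$ be $\theta_{\chi\chi'}$ times the product of the two corresponding truncated Gaussian densities. The conditional density of $V$ is
\[
p=p_{\rm wild}+p_{\rm link}+p_0,\qquad p_0=p_{\rm cc}+p_{\rm ch}+p_{\rm hc}+\alpha p_{\rm hh}.
\]
Here $p_{\rm wild}$ comes from the outcomes that are not tame, and $p_{\rm link}$ is $(1-\alpha)p_{\rm hh}$ convolved with the uniform law on $\{r(1,-1):|r|\le A\}$.

Fix a line in $(V,Y)$-space, parametrized so that increasing the parameter by $1$ adds $u$. Let $g$ be the density of $Y$ along it. Then $\log g$ is Lipschitz with constant $2d/\beta=1/(4A)$. All integrals below are over this line, and $M=\int pg$. Call a point \emph{outer} if $R/3\le|V_1|,|V_2|\le R$. We will prove that
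\begin{align}
(p_{\rm wild}+p_{\rm link}+p_0\one_{\rm not\ outer})\,g&\le 2M/A\quad\text{at every point},\label{eq:flat}\\
\int_{\rm outer}p_0\,g&\le8\alpha M.\label{eq:outer}
\end{align}
An interval of length $4$ then has mass at most $(8/A+8\alpha)M\le M/7$, as required.

\emph{Proof of~\eqref{eq:flat}.}
A nonnegative function is at most $2/A$ times its integral at any point from which we can move a distance $A$, in some direction, without losing more than half of its value. Such bounds can be summed over mixtures, so we check each component separately.

The density $p_{\rm link}$ is a mixture of uniform densities on intervals of length $2A$. We move inside the interval, and $g$ loses at most a factor $e^{1/4}$.

The density $p_{\rm wild}$ is a mixture of products of a shifted Laplace density and a shifted truncated Gaussian. We move in the direction that takes the Gaussian coordinate toward its center. The Gaussian, the Laplace density, and $g$ lose factors at most $e^{1/8}$, $e^{1/8}$, and $e^{1/4}$, whose product is less than $2$.

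Finally, consider a component of $p_0$, with variances $s_1^2,s_2^2\in\{s^2,2s^2\}$, at a point of $[-R,R]^2$ that is not outer. By symmetry assume $V_1/s_1^2\ge V_2/s_2^2$, and move to $(V_1-r,V_2+r)$ for $0\le r\le A$. Leaving the square would require $V_2>R-A$ or $V_1<-(R-A)$. Since $R\ge3A$, the first case forces $V_1\ge R/3$ and the second forces $V_2\le-R/3$, so the point would be outer. Hence we stay in the square. The exponent $V_1^2/(2s_1^2)+V_2^2/(2s_2^2)$ has nonpositive initial derivative and second derivative at most $2/s^2$, so it grows by at most $1/4$. Including $g$, we lose a factor at most $e^{1/2}<2$.

\emph{Proof of~\eqref{eq:outer}.}
Let $q$ and $q'$ be the numbers of hot neighbors of $a$ and $a'$, not counting each other. Both are fixed by the conditioning.

\begin{itemize}
\item \textbf{Case I: $q,q'<k$.}
Up to a common normalization, $\theta_{\chi\chi'}$ is the prior probability of the two types, times one likelihood factor for each noise other than $\zeta_e$. A zero contribution has factor $1$ if the noise is inactive, and factor $\alpha$ (for a link) or $1-\eta$ (for a block) if it is active. A nonzero contribution has factor $0$ if the noise is inactive. Making $a$ hot deactivates nothing, and it activates at most $q$ of these link noises and at most $\Delta$ block noises. Since $(1-\eta)^\Delta\ge1/2$,
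\[
\theta_{\mathrm h\chi'}\ge\tfrac12\eta\alpha^k\,\theta_{\mathrm c\chi'},
\]
and likewise for $a'$. For $R/3\le|z|\le R$, the hot density at $z$ is at least $2^{-1/2}e^{z^2/(4s^2)}\ge2^{-1/2}e^{25k^2}$ times the cold density. For large $k$, each of $p_{\rm cc},p_{\rm ch},p_{\rm hc}$ is therefore at most $\alpha p_{\rm hh}$ at outer points, and so $p_0\le4\alpha p_{\rm hh}$ there. On the other hand,
\[
M\ge\int p_{\rm link}\,g\ge(1-\alpha)e^{-1/4}\int p_{\rm hh}\,g\ge\tfrac12\int p_{\rm hh}\,g .
\]
This proves~\eqref{eq:outer}.

\item \textbf{Case II: $q\ge k$ or $q'\ge k$.}
Assume $q\ge k$. Then $L_a$ is active for all types of $a$ and $a'$. Each component of $p_0$ has a counterpart in $p_{\rm wild}$ that differs only in having $L_a\ne0$, and whose weight is at least $\eta$ times as large. For $R/3\le|z|\le R$, the density of $U_a$ at $z$ is at most $e^{-25k^2}$, while the density of $U_a$ plus a Laplace variable is at least $e^{-2R/\beta}/(2\beta)$. For large $k$ we get $p_0\le\alpha p_{\rm wild}$ at outer points, which proves~\eqref{eq:outer}.\qedhere
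\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Given the types, every term of $W$ has mean zero. Let $H=R+Ak$. If $a$ has fewer than $k$ hot neighbors, then $|W_a|\le H$. The opposite event has probability at most $(\Delta\eta)^k\le e^{-9k^3}$, and conditioned on it, $\E(|W_a|-H)_+\le A\Delta+\beta$. This proves (a).

Passing from $\pi$ to $\pi'$ adds at most one link. Given the types, this only activates further independent mean-zero noises. Since $\T_uF$ is convex, Jensen's inequality gives $\E\,\T_uF(\tX_\pi)\le\E\,\T_uF(\tX_{\pi'})$. By Lemmas~\ref{lem:wide} and~\ref{lem:transform}(b), the right side is at most $\E F(\tX_{\pi'})$.
\end{proof}

\subsection{Analysis of the Reservoirs}

It remains to prove Proposition~\ref{prop:reservoir}. This part is deterministic. A \emph{profile} $z$ assigns a real number $z_{v,q}$ to each position, with value zero at unused positions. Write $\bar z(D)$ for its average over an interval $D$, and put
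\[
\Phi(z)=\sum_a\bar z(a^+)\,w_a .
\]
Let $\Gap(z)$ be the sum, over all links, of the squared difference between the values at the link's two positions. The \emph{oscillation} of $z$ on an interval of positions of one vertex is its maximum minus its minimum there. Let $\Osc(z)$ be the largest sum of squared oscillations over a family of disjoint intervals, each with at most $2\Delta$ positions.

\begin{lemma}\label{lem:rep}
If $z$ depends only on the input, then $\Phi(z)$ has a representation with $\|c\|^2\le\frac1\Delta\sum_{v,q}z_{v,q}^2$, and one with $\|c\|^2\le2\,\Gap(z)+4d\,\Osc(z)$.
\end{lemma}
\begin{proof}
For the first, use $w_a=y_a$ and the Cauchy--Schwarz inequality. For the second, let $D^\uparrow$ denote the parent of a dyadic interval $D$ that is not a whole block. For a position $(v,q)$ in block $a$, telescoping gives $z_{v,q}=\bar z(a)+\sum_{D\ni(v,q),\,D\ne a}(\bar z(D)-\bar z(D^\uparrow))$. Therefore
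\[
\Phi(z)=\sum_{v,q}z_{v,q}f_{v,q}+\sum_a\bigl(\bar z(a^+)-\bar z(a)\bigr)y_a-\sum_{D\text{ not a block}}\bigl(\bar z(D)-\bar z(D^\uparrow)\bigr)y_D .
\]
The two flows of a link are opposite, so the first sum can be written with one singleton coordinate per link and squared norm $\Gap(z)$. In the second sum, the intervals $a\cup a^+$ form two disjoint families, so the squared norm is at most $2\,\Osc(z)$. Each of the $d-1$ levels of the third sum also has squared norm at most $2\,\Osc(z)$. Combining these gives the bound. The identities hold for arbitrary flows that are opposite on each link, so they persist as the input continues.
\end{proof}

\paragraph{Running the Averaging Backward.}
Number the links $1,\dots,E$ in order of creation. If link $e$ joins vertices $i<j$, let $\xi_e=\one_i-\one_j$. Its transfer is $b_e=-\rho\ip{\xi_e}{Z^{e-1}}$, and $Z^e=Z^{e-1}+b_e\xi_e+\ell_e$, where $\ell_e$ is the vector of the two released amounts. Given a vector $\lambda^E$ and a set $S\subseteq[E]$, define
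\[
\gamma_e=\ip{\lambda^e}{\xi_e}+\one[e\in S],\qquad \lambda^{e-1}=\lambda^e-\rho\gamma_e\xi_e .
\]
Then $\ip{\lambda^e}{Z^e}+\one[e\in S]\,b_e=\ip{\lambda^{e-1}}{Z^{e-1}}+\ip{\lambda^e}{\ell_e}$. Let $z_{v,q}=\lambda^e_v$ if the $q$-th link at $v$ is $e\le E$, and let $z_{v,q}=0$ otherwise. Each link of $a^+$ releases $w_a/\Delta$, and $w_a$ never changes after $a$ closes. Summing over $e$ therefore gives
\begin{equation}\label{eq:dual}
\ip{\lambda^E}{Z^E}+\sum_{e\in S}b_e=\Phi(z).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:reservoir}(b)]
Take $\lambda^E=0$ and $|S|=m$. Summing $\|\lambda^{e-1}\|^2-\|\lambda^e\|^2$ over $e$ gives
\[
0\le\|\lambda^0\|^2=2\rho\sum_{e\in S}\gamma_e-2\rho(1-\rho)\sum_e\gamma_e^2 .
\]
By Cauchy--Schwarz, $\sum_e\gamma_e^2\le m/(1-\rho)^2\le2m$. Hence $\Gap(z)=\sum_e(\gamma_e-\one[e\in S])^2\le6m$. Link $e$ changes the profile by $\rho|\gamma_e|$ at each of its two vertices, and the profile is zero from the last link of each vertex onward. Thus $\Osc(z)\le2\Delta\cdot2\rho^2\sum_e\gamma_e^2\le8m$. Now apply~\eqref{eq:dual} and Lemma~\ref{lem:rep}.
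\end{proof}

For part (a), take $S=\emptyset$ and $\lambda^E=\one_{v^*}$, so that $Z^E_{v^*}=\Phi(z)$. Every $\lambda^e$ is now a probability vector. A backward step replaces two values $p\ge p'$ by $p-\rho(p-p')$ and $p'+\rho(p-p')$. The next two lemmas show that the small values of $z$ vary slowly and that the large values are few.

\begin{lemma}\label{lem:smooth}
For every $h>0$, we have $\Gap(z\wedge h)\le2h\sqrt\Delta$ and $\Osc(z\wedge h)\le42h\sqrt\Delta$.
\end{lemma}
\begin{proof}
The potential $\Psi_h(\lambda)=\sum_v\int_0^{\lambda_v}(h-r)_+\,dr$ lies in $[0,h]$. A backward step increases it by
\begin{equation}\label{eq:gain}
\int_0^{\rho(p-p')}\bigl[(p-r)\wedge h-(p'+r)\wedge h\bigr]\,dr .
\end{equation}
Let $\delta=p\wedge h-p'\wedge h\le p-p'$. The integrand is nonnegative and at least $\delta-2r$. Integrating up to $\rho\delta$ shows that the increase is at least $\rho\delta^2/2$. Hence $\Gap(z\wedge h)\le2h/\rho$.

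For the second bound, we classify the increments of $z\wedge h$ between consecutive positions. A step with $p'\ge h$ causes no increment.

A step with $p\le2h$ causes two \emph{small} increments, each at most $\rho(p-p')$. Their squares sum, over all such steps, to at most $2\rho^2\,\Gap(z\wedge2h)\le8\rho h$.

A step with $p>2h$ and $p'<h$ leaves the upper value above $3h/2$, and causes one \emph{large} increment $\iota=\min\{\rho(p-p'),h-p'\}$. In~\eqref{eq:gain} for $\Psi_{2h}$, the integrand is at least $h/2$ for $r\le\iota$. These increments therefore sum to at most $4$. We also count as large the drop to zero after the last link of $v^*$, which is at most $1$.

Suppose the absolute small and large increments inside an interval sum to $J$ and $J'$. The oscillation there is at most $J+(J'\wedge h)$, so its square is at most $2J^2+2hJ'$. Applying Cauchy--Schwarz to $J$ and summing over disjoint intervals,
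\[
\Osc(z\wedge h)\le2\cdot2\Delta\cdot8\rho h+10h\le42h\sqrt\Delta .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:count}
For $\Delta^{-3/4}\le h\le1$, at most $O(\sqrt\Delta/h^2)$ positions have $z_{v,q}\ge h$.
\end{lemma}
\begin{proof}
For $r\ge0$ let $h_r=\frac h2+\frac h{2(r+1)}$ and $g_r=(h_r-h_{r+1})/2$. Let $N_r$ count the positions with value at least $h_r$. We bound $N_r$ in terms of $N_{r+1}$.

Call a link \emph{high} if both of its positions have value at least $h_r-g_r$. If a position counted by $N_r$ is on a link that is not high, then that link adds at least $g_r^2$ to $\Gap(z\wedge h)$. There are at most $2h\sqrt\Delta/g_r^2$ such positions.

To count the high links, define a \emph{run} as a maximal interval inside one block on which $z\ge h_{r+1}$, provided that it contains a value at least $h_r-g_r$. At most $N_{r+1}/\Delta$ runs are whole blocks. Any other run can be extended by one position to an interval on which $z\wedge h$ oscillates by at least $g_r$. Taking alternate runs at each vertex splits these extended intervals into two disjoint families. By Lemma~\ref{lem:smooth}, the total number of runs is at most
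\[
N_{r+1}/\Delta+84h\sqrt\Delta/g_r^2 .
\]

The \emph{span} of a run is the range of indices from its first link to its last. If $e$ is in the span of a run at $v$, then $\lambda^e_v\ge h/2$. Runs at one vertex have disjoint spans, so each index lies in at most $2/h$ spans. Every high link joins two runs with intersecting spans. Moreover, two runs are joined by at most one link, because the link graph is simple. Charging each high link to the run that starts later, we find at most $2/h$ high links per run. Each has two positions, so
\[
N_r\le\frac{2h\sqrt\Delta}{g_r^2}+\frac4h\Bigl(\frac{N_{r+1}}\Delta+\frac{84h\sqrt\Delta}{g_r^2}\Bigr)\le\frac{N_{r+1}}2+O\Bigl(\frac{(r+1)^4\sqrt\Delta}{h^2}\Bigr).
\]
Since $N_r\le2E$, we have $2^{-r}N_r\to0$. Iterating the inequality gives $N_0=O(\sqrt\Delta/h^2)$, with no dependence on $E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reservoir}(a)]
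Let $\varepsilon=\Delta^{-3/4}$ and write $\Phi(z)=\Phi(z\wedge\varepsilon)+\Phi((z-\varepsilon)_+)$. By Lemmas~\ref{lem:rep} and~\ref{lem:smooth}, the first term has a representation of squared norm $O(d\varepsilon\sqrt\Delta)=O(k^2\Delta^{-1/4})$. Applying Lemma~\ref{lem:count} to the $O(k^2)$ values $h=2^l\varepsilon\le1$ gives $\sum_{v,q}(z_{v,q}-\varepsilon)_+^2=O(k^2\sqrt\Delta)$. By Lemma~\ref{lem:rep}, the second term has a representation of squared norm $O(k^2\Delta^{-1/2})$. Adding the two representations completes the proof.
\end{proof}

\section{Negative Results}

Both of our bounds are tight. The argument is that of Ajtai et al.~\cite{AAN98}, and we include it for completeness.

\begin{proposition}[\cite{AAN98}]
Every randomized algorithm has unfairness $\Omega((\log n)^{1/3})$, even with unit weights. Moreover, for every integer $1\le h\le n/2$, there are an input, a time $t$, and a vertex $v$ with $\Pr[|x_v(t)|\ge h]\ge2^{-h^3}$.
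\end{proposition}
\begin{proof}
Take $2h$ unused vertices. While all their imbalances lie strictly between $-h$ and $h$, two of them are equal. An edge between these two raises $\|x\|^2$ by $2$ under either sign. An adversary who sees the signs therefore forces some imbalance to $\pm h$ within $h^3$ steps.

An oblivious adversary can guess the signs uniformly at random and stop when the guessed imbalance of some vertex reaches $\pm h$. Whatever the algorithm's coins and the earlier input, all guesses are correct with probability at least $2^{-h^3}$. Averaging over the guesses gives the second claim.

For the first claim, let $h=\lfloor(\frac12\log_2n)^{1/3}\rfloor$ and repeat the experiment on $\lfloor n/(2h)\rfloor$ disjoint groups. With probability $1-o(1)$ one experiment succeeds, and its imbalance remains until the end. Averaging again gives a fixed input.
\end{proof}

\section{Carpools of Arbitrary Size}

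We finally return to general groups. On day $t$, a vector $p_t\in[0,1]^n$ with an integer sum arrives. The algorithm must output $\hat p_t\in\{0,1\}^n$ with the same sum, agreeing with $p_t$ wherever $p_t$ is $0$ or $1$. The carpool problem is the case in which $p_t$ is the uniform distribution on the day's group. We use the standard bit-by-bit reduction~\cite{LSV86,AAN98}, with a precision that increases over time.

\begin{theorem}\label{thm:groups}
For every $n\ge2$ there is a randomized online algorithm such that, for every input and every $t$,
\[
\E\Bigl\|\sum_{t'\le t}(\hat p_{t'}-p_{t'})\Bigr\|_\infty=O((\log n)^{1/3}).
\]
\end{theorem}
\begin{proof}
Run independent copies $1,2,\dots$ of the algorithm of Theorem~\ref{thm:main}. On day $t$, first round each entry of $p_t$ up or down to a multiple of $2^{-t}$, preserving the sum. Over all days this costs at most $1$ per agent.

Then, for $\ell=t,t-1,\dots,1$, consider the entries that are odd multiples of $2^{-\ell}$. Their number is even because the sum is an integer. Pair them in order and give the pairs to copy $\ell$ as edges of weight $1$. According to the returned sign, add $2^{-\ell}$ to one entry of each pair and subtract it from the other. The entries stay in $[0,1]$, and entries equal to $0$ or $1$ never change, so the result is a valid $\hat p_t$.

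The input of copy $\ell$ depends only on the vectors $p_t$ and on the copies with larger index. Conditioned on those copies, it is oblivious. The expected error is thus at most $1+\sum_\ell2^{-\ell}\,O((\log n)^{1/3})$.
\end{proof}

\end{document}
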